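\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\kk{\Bbbk}
\newcommand\go{\mathsf{I}}
\newcommand\cB{\mathcal{B}}
\newcommand\cF{\mathcal{F}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cS{\mathcal{S}}
\newcommand\fS{\mathfrak{S}}
\newcommand\bn{\mathbf{n}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Kar}{Kar}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Tilt}{Tilt}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
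\numberwithin{equation}{section}
\setlist[enumerate]{label=(\alph*)}

\begin{document}

\title{Diagrammatics for $F_4$ over $\Z[1/6]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gandhi, Savage and Zainoulline defined a category of trivalent graphs with a full functor to the modules of the complex Lie algebra of type $F_4$. We prove that this functor is defined and fully faithful over every commutative ring in which $6$ is invertible. In every characteristic other than $2$ and $3$, the graphs therefore present the category of tilting modules for the algebraic group of type $F_4$. Both excluded primes are genuine exceptions. We also show that the spanning set conjectured by these authors does not span, and we give a basis of ladder diagrams instead.
\end{abstract}

\maketitle

\section{Introduction}

The invariant theory of the natural module of a symplectic group does not depend on the characteristic. By work of De Concini and Procesi \cite{DP76}, over any field the homomorphisms between its tensor powers are spanned by Brauer diagrams, and the relations among these come from Pfaffians; see also \cite{LZ15}. Such presentations are especially useful in positive characteristic, where they give access to tilting modules. Web categories play the same role in type $A$ \cite{Eli15} and type $C_2$ \cite{Bod20}; see \cite{Tub26} for an account that includes type $G_2$.

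In type $F_4$, Gandhi, Savage and Zainoulline \cite{GSZ21} introduced a monoidal category $\cF$ of trivalent graphs, building on identities from \cite{Cvi08,Thu04}. Its main relation is the Cayley--Hamilton identity of the Albert algebra, and two further relations remove squares and pentagons. Over $\C$, they constructed a full functor $\Phi$ from $\cF$ to the modules of type $F_4$, which is essentially surjective on the additive Karoubi envelope $\Kar(\cF)$. They conjectured that $\Phi$ is faithful, and proposed a spanning set for the morphism spaces. Their proof of fullness uses compact groups and says nothing about any given prime. For a quantum analogue, Savage and Westbury \cite{SW22} proved fullness and left open both faithfulness and the evaluation of closed diagrams. Computer evaluations of closed graphs were used in \cite{Thu04,Wes26} to restrict the possible values of the loop.

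In this paper we determine exactly where the presentation of \cite{GSZ21} is valid. Let $\kk$ be any commutative ring in which $6$ is invertible, let $G$ be the split group of type $F_4$ over $\kk$, and let $V$ be its module of rank $26$. Writing $\go$ for the generating object of $\cF$, we prove (Theorem~\ref{main}) that
\[
\Phi \colon \cF(\go^{\otimes m},\go^{\otimes n}) \longrightarrow \Hom_G(V^{\otimes m},V^{\otimes n})
\]
is an isomorphism of free $\kk$-modules for all $m,n$. When $\kk$ is a field, we obtain an equivalence
\[
\Kar(\cF) \simeq \Tilt(G)
\]
with the category of tilting modules. In characteristic zero this is \cite[Conj.~5.7]{GSZ21}. The main point is that no prime $p \ge 5$ has to be excluded. The theorem holds below the Coxeter number, at $p=7$ where the bigon vanishes, and at $p=13$ where the loop vanishes. It fails at $2$ and at $3$ (Proposition~\ref{two} and Remark~\ref{three}). The other conjecture, \cite[Conj.~5.9]{GSZ21}, turns out to be false for graphs with six endpoints (Theorem~\ref{false}).

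The proof is by hand. The coroot of the highest root splits $V$ into pieces of ranks $6$, $14$, $6$, on which a subgroup $\Sp_6$ acts. We show that the defining relations of $\cF$ already contain the invariant theory of this subgroup. Modulo morphisms that factor through fewer strands, the endomorphisms of $\go^{\otimes n}$ form a Brauer algebra of parameter $-6$ modulo its Pfaffian relations. The calculations behind this divide only by $2$ and $3$. They also give an algorithm that evaluates every closed graph. Adding one strand at a time then produces a basis of ladder diagrams.

Isolating the part of $V^{\otimes n}$ that does not occur in lower tensor powers is an idea used by Wenzl \cite{Wen03} in type $E$. Our ladders are a coarser version of the light ladders of Elias \cite{Eli15}, and our use of tilting modules is in the spirit of \cite{AST18}. We do not treat the quantum category of \cite{SW22}.

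\section{The diagrammatic category}

Unless stated otherwise, $\kk$ is a commutative ring in which $6$ is invertible, and categories are $\kk$-linear.

Consider the free strict symmetric monoidal category on a symmetrically self-dual object $\go$ with a symmetric morphism from $\go^{\otimes 3}$ to the unit. Its morphisms $\go^{\otimes m} \to \go^{\otimes n}$ are the linear combinations of trivalent graphs with $m$ bottom and $n$ top endpoints; how a graph is drawn does not matter. It is generated by the crossing $s$, the cap, the cup and the \emph{merge} $\go^{\otimes 2} \to \go$. The \emph{split} is the reflection of the merge.

We write graphs as formulas. We label the endpoints by letters, and write $(a,b)$ for the cap and $ab$ for the merge, so that $(ab,c)$ is symmetric in $a,b,c$. An expression that is linear in each letter denotes a morphism, and a nonlinear identity stands for its full linearization. Put
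\[
M_a z = az, \qquad P_{a,b}z = (b,z)a, \qquad U_{a,b} = P_{a,b}-P_{b,a},
\]
and write $\Tr$ for closing up a strand. Thus $\Tr(M_{a_1} \dotsm M_{a_n})$ is the $n$-gon, and $\Tr(XP_{a,b}) = (Xa,b)$.

\begin{defin}[{\cite[Defs.~2.1, 2.5]{GSZ21}}] \label{Fdef}
Let $\cF = \cF_\kk$ be the quotient of this category by the relations
\begin{gather}
\Tr(1) = 26, \qquad \Tr(M_a) = 0, \qquad \Tr(M_aM_b) = 14(a,b), \label{small}\\
a(bc)+b(ca)+c(ab) = (b,c)a+(c,a)b+(a,b)c, \label{CH}\\
\Tr(M_aM_bM_cM_d) = 5\big[(a,b)(c,d)+(a,d)(b,c)+(ab,cd)+(ad,bc)\big]-9(a,c)(b,d), \label{square}\\
\Tr(M_{a_1} \dotsm M_{a_5}) = \sum_{\text{cyclic}} \Big[ -2\big(a_1a_2,a_3(a_4a_5)\big) - \tfrac74 (a_1,a_2)(a_3a_4,a_5) + \tfrac94 (a_1,a_3)(a_2a_4,a_5) \Big]. \label{pent}
\end{gather}
We abbreviate $\cF(\go^{\otimes m},\go^{\otimes n})$ to $\cF(m,n)$.
\end{defin}

\begin{rem}
This is the category $\cF_{\alpha,\delta}$ of \cite{GSZ21} with $\alpha=14$ and $\delta=26$. Multiplying the cap by $6$ and dividing the cup by $6$ identifies it with $\cF_{7/3,26}$. The coefficients are computed in $\mathbb{Q}$ and then mapped to $\kk$, which is why the definition makes sense in characteristic $7$.
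\end{rem}

Define $D_{a,b} = [M_a,M_b]+2U_{a,b}$. Relation \eqref{CH} can be rewritten in the two forms
\begin{align}
M_aM_b+M_bM_a &= -M_{ab}+(a,b)+P_{a,b}+P_{b,a}, \label{anti}\\
2M_aM_b &= D_{a,b}-M_{ab}+(a,b)-P_{a,b}+3P_{b,a}. \label{prod}
\end{align}
From \eqref{small} and \eqref{anti} we get the triangle relation $\Tr(M_aM_bM_c) = -6(ab,c)$. Hence any cycle of length at most five can be removed, lowering the number of vertices.

\begin{lem} \label{der}
Put $D = D_{a,b}$ and $D' = D_{c,d}$.
\begin{enumerate}
\item The operator $D$ is a skew derivation, and $(Dc,d) = (D'a,b)$.
\item We have $\Tr(XD) = 18(Xa,b)$ for every skew derivation $X$.
\item We have $\Tr(DD'M_v) = 0$.
\item We have $6(DD'x,y)-(x,y)\Tr(DD') = -8(Dx,D'y)-2\Tr(M_yD'DM_x)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Skewness and the symmetry are visible in
\[
(Dc,d) = (bc,ad)-(ac,bd)+2(b,c)(a,d)-2(a,c)(b,d).
\]
By \eqref{anti}, $M_{xx} = -2M_x^2+(x,x)+2P_{x,x}$, so $[M_x,M_{xx}] = -2U_{x,xx}$. Thus $D_{x,xx}=0$, and so $(Dx,xx) = (D_{x,xx}a,b) = 0$. The linearization says that $D$ is a derivation.

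(b) We have $\Tr(X[M_a,M_b]) = \Tr(M_{Xa}M_b) = 14(Xa,b)$ and $\Tr(XU_{a,b}) = 2(Xa,b)$.

(c) Put $C=[M_a,M_b]$, $C'=[M_c,M_d]$, $U=U_{a,b}$ and $U'=U_{c,d}$. Take \eqref{pent} for the letters $a,b,c,d,v$, and antisymmetrize in $a,b$ and in $c,d$. A term disappears if $a,b$ or $c,d$ share a vertex or a cap. The surviving trees are $(dv,a(bc))$ and $(bc,d(va))$, which give $\Tr(CU'M_v)$ and $\Tr(UC'M_v)$. The antisymmetrization of $(b,c)(ad,v)$ is $Z = \Tr(UU'M_v)$. The second group of terms in \eqref{pent} gives $-\frac74 Z$, and the third gives $\frac94(-Z-Z+Z)$. Therefore
\[
\Tr(CC'M_v) = -2\Tr(CU'M_v)-2\Tr(UC'M_v)-4\Tr(UU'M_v),
\]
which is the assertion.

(d) By transposition and (b), $\Tr(D'DD_{x,y}) = \frac12\Tr([D',D]D_{x,y}) = 9([D',D]x,y)$. Now \eqref{prod} and (c) give
\[
2\Tr(D'DM_xM_y) = 9([D',D]x,y)+(x,y)\Tr(D'D)-(D'Dx,y)+3(DD'x,y),
\]
and we rearrange.
\end{proof}

Pairing tensors factor by factor, define $E,H \in \cF(2,2)$ by
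\[
\big(E(a \otimes b),c \otimes d\big) = -\tfrac13 (D_{a,b}c,d), \qquad \big(H(a \otimes b),c \otimes d\big) = (ac,bd).
\]
The morphism $E$ is six times the idempotent $e_1$ of \cite[\S6]{GSZ21}. Lemma~\ref{der}(a),(b) and \eqref{prod} give
\begin{equation} \label{EH}
sE = Es = -E, \qquad E^2 = 6E, \qquad 2H = 3E+3s-1+\text{cup} \circ \text{cap}-\text{split} \circ \text{merge}.
\end{equation}
Write $E_{ij}=E_{ji}$ and $s_{ij}$ for $E$ and $s$ acting on strands $i$ and $j$.

\begin{lem} \label{brauer}
For distinct $i,j,k$, the difference $E_{jk}E_{ij}-s_{ik}E_{ij}$ is a linear combination of morphisms $E_{jk}\,u\,r\,E_{ij}$. Here, up to permutations of the strands, $r$ is a single cap or merge, and $u$ is a single cup or split.
\end{lem}

\begin{proof}
Take $(i,j,k)=(1,2,3)$, apply both morphisms to $a \otimes b \otimes x$, and pair with $y \otimes c \otimes d$. We obtain $\frac19(DD'x,y)$ and $\frac13(x,y)(Dc,d) = \frac1{54}(x,y)\Tr(DD')$. So their difference is $\frac1{54}$ times the right side of Lemma~\ref{der}(d). Up to a scalar, $Dx$ arises from $E(a \otimes b) \otimes x$ by one cap, and $DM_x$ arises by one merge. The same holds for $D'y$ and $M_yD'$.
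\end{proof}

Call an expression in letters $x_i$, $y_i$, $v$ \emph{null} if it is a linear combination of expressions containing some $D_{x_i,x_j}$ or some $D_{y_i,y_j}$.

\begin{lem} \label{null}
The following expressions are null:
\[
\sum_{\sigma \in \fS_4} \sgn(\sigma) \prod_{i=1}^4 (x_i,y_{\sigma(i)}), \qquad
\sum_{\sigma \in \fS_3} \sgn(\sigma) \sum_{j=1}^3 (x_jv,y_{\sigma(j)}) \prod_{i \ne j} (x_i,y_{\sigma(i)}).
\]
\end{lem}

\begin{proof}
Introduce Grassmann variables $\zeta_i,\zeta_i'$, and put $\xi = \sum \zeta_ix_i$ and $\eta = \sum \zeta_i'y_i$. Grassmann coefficients are multiplied in their order of appearance. Then $\xi\xi = \eta\eta = 0$, while $w = \xi\eta = -\eta\xi$ and $t = (\xi,\eta) = -(\eta,\xi)$ are even. Also $(\xi,w) = (\eta,w) = 0$. Write $\equiv$ for equality modulo null expressions.

Summing $D_{x_i,x_j}z \equiv 0$ against $\zeta_i\zeta_j$ gives $\xi(\xi z) \equiv -2\xi\,(\xi,z)$, and likewise for $\eta$. Hence
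\[
\xi w \equiv -2t\xi, \qquad \eta w \equiv -2t\eta, \qquad (w,w) = (\xi,\eta w) \equiv -2t^2.
\]
Relation \eqref{CH} for $\xi,\eta,w$ reads $ww+\xi(\eta w)+(\xi w)\eta = tw$, so $ww \equiv 5tw$. Relation \eqref{CH} for $w,w,w$ now gives
\[
25t^2w \equiv (ww)w = (w,w)w \equiv -2t^2w.
\]
Since $27$ is invertible, $t^2w \equiv 0$. Pairing with $w$ and with $v$ gives $t^4 \equiv 0$ and $t^2(w,v) \equiv 0$. The coefficient of $\prod_{i \le 4}\zeta_i\zeta_i'$ in $t^4$ is $24$ times the first expression. The coefficient of $\prod_{i \le 3}\zeta_i\zeta_i'$ in $t^2(w,v)$ is twice the second.
\end{proof}

\section{Reduction of diagrams} \label{sec:reduce}

In this section we find spanning sets for the morphism spaces of $\cF$. A \emph{neutral step} is a permutation of the strands or some $E_{ij}$. A \emph{lowering step} is a cap or merge applied to two strands, its \emph{support}, followed by a permutation. A \emph{raising step} is the reflection of a lowering step. A \emph{word} is a composite of steps, and its \emph{width} is the largest number of strands in any of its objects, including the source and target. Words span all morphism spaces.

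\begin{lem} \label{narrow}
If $m,n \le 3$, then any graph in $\cF(m,n)$ with at most six vertices is a linear combination of words of width at most $\max(m,n)$.
\end{lem}

\begin{proof}
We first reduce to forests. Cycles of length at most five can be removed, so only the hexagon remains. By \eqref{anti}, exchanging two adjacent legs of the hexagon changes its sign, modulo forests and graphs with at most six vertices and a shorter cycle. Rotating its legs is an odd permutation which fixes it. Since $2$ is invertible, the hexagon is a combination of forests.

For forests we induct on the number of vertices plus endpoints. A strand running from bottom to top without meeting a vertex can be set aside. If two bottom endpoints share a cap or a vertex, we split off a lowering step, and we argue similarly at the top. Otherwise every component has at least two vertices, and every \emph{cherry}, that is, every vertex carrying two endpoints, has one at the bottom and one at the top. If a cherry is adjacent to a vertex carrying an endpoint, then these two vertices form a copy of $H$ attached to two bottom or two top endpoints. We split it off and use \eqref{EH}. The only remaining tree has three cherries around a central vertex. Applying \eqref{CH} to one of its inner edges gives smaller forests and two trees covered by the previous cases.
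\end{proof}

\begin{prop} \label{valley}
Every morphism of $\cF$ is a linear combination of words in which all lowering steps are performed before all raising steps. In particular, every closed graph is a scalar.
\end{prop}

\begin{proof}
A \emph{peak of height $n$} is a word $rhu$, where $u$ is a raising step ending with $n$ strands, $h$ consists of neutral steps, and $r$ is a lowering step. We claim that it is a combination of words of width less than $n$. This suffices. Indeed, attach to each non-neutral step the larger of its two numbers of strands. Replacing a peak removes two copies of $n$ from the resulting multiset and inserts only smaller numbers, so the process terminates.

Absorbing a permutation into $r$, we may assume that $h = E_{p_1} \dotsm E_{p_\ell}$ for some pairs $p_i$. We induct on $\ell$. If two pairs meet, choose $p_i \cap p_j \ne \varnothing$ with $j-i>0$ minimal. Then $E_{p_i}$ commutes with the factors between them, so we may assume that $j=i+1$. If $p_i=p_j$, we use $E^2=6E$. Otherwise Lemma~\ref{brauer} expresses $rhu$ through a peak with $\ell-1$ factors and through composites of two peaks, each with fewer than $\ell$ factors.

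We may therefore assume that the pairs are disjoint. If $p_i$ misses the support of $r$ or of $u$, then $E_{p_i}$ slides out of the peak. So we may assume that each pair meets both supports. Then $\ell \le 2$, and the pairs and supports together involve at most four of the $n$ strands. On these strands the peak is a combination of graphs with at most six vertices, and the claim follows from Lemma~\ref{narrow}.
\end{proof}

\begin{defin}
Let $\cS_n$ be the quotient of $\cF(n,n)$ by the span of the morphisms that factor through fewer than $n$ strands. Let $\cQ(n,n')$ be the quotient of $\cF(n+1,n')$ by the span of
\begin{itemize}
\item the morphisms $f \circ (g \otimes 1_\go)$ with $g \in \cF(n,k)$ and $k<n$, and
\item the morphisms $g \circ f$ with $g \in \cF(k,n')$ and $k<n'$.
\end{itemize}
It is an $(\cS_{n'},\cS_n)$-bimodule.
\end{defin}

We label the bottom endpoints of an element of $\cQ(n,n')$ by $x_1,\dotsc,x_n,v$, and its top endpoints by $y_1,\dotsc,y_{n'}$. Exchanging the $x$'s with the $y$'s identifies $\cQ(n,n')$ with $\cQ(n',n)$. It follows from the definition that
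\begin{equation} \label{easy}
\cQ(n,n+1) = \cS_{n+1}, \qquad \cQ(n,n') = 0 \quad \text{if } |n-n'| \ge 2.
\end{equation}
Let $\mu_i \in \cQ(n,n)$ be the class of the morphism applying $M_v$ to the $i$-th strand.

Let $\cB$ be the Brauer category with loop value $-6$, and let $B_n = \cB(n,n)$, with its usual generators $\sigma_i$ and $e_i$. Let $B_n^\bullet$ be the $(B_n,B_n)$-bimodule with basis the Brauer diagrams carrying a dot on one strand, where a dotted closed loop is zero. We identify
\[
B_n^\bullet = \cB(n+2,n) \circ (1_n \otimes \varpi), \qquad \varpi = \tfrac12(1+\sigma_1)+\tfrac16 e_1 \in B_2,
\]
by cutting the dotted strand and attaching its two ends to the idempotent $\varpi$.

A \emph{Pfaffian element} of $\cB(m,n)$ is obtained by choosing eight endpoints, fixing a matching of the others, and summing over all matchings of the eight. The Pfaffian elements of $B_n^\bullet$ are those of $\cB(n+2,n)$ composed with $1_n \otimes \varpi$.

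\begin{prop} \label{top}
\begin{enumerate}
\item There is a surjective algebra homomorphism $B_n \to \cS_n$ with $\sigma_i \mapsto -s_{i,i+1}$ and $e_i \mapsto -E_{i,i+1}$.
\item There is a surjective bimodule homomorphism $B_n^\bullet \to \cQ(n,n)$ sending the identity diagram with a dot on strand $i$ to $\mu_i$.
\item Both maps kill all Pfaffian elements.
\end{enumerate}
\end{prop}

\begin{proof}
(a) By Lemma~\ref{brauer}, $E_{jk}E_{ij} = s_{ik}E_{ij}$ in $\cS_n$. Together with \eqref{EH}, this gives the standard defining relations of $B_n$. Surjectivity follows from Proposition~\ref{valley}.

(b) In $\cQ(n,n)$, permutations permute the $\mu_i$, and $E_{jk}$ commutes with $\mu_i$ for $i \ne j,k$. Moreover,
\[
E_{ij}\mu_i = E_{ij}\mu_j, \qquad \mu_iE_{ij} = \mu_jE_{ij}, \qquad E_{ij}\mu_iE_{ij} = 0.
\]
For the first equality, put $D' = D_{y_i,y_j}$. The difference of the two sides is a multiple of $([D',M_v]x_i,x_j) = (D'v,x_ix_j)$, which vanishes in $\cQ(n,n)$. The second equality is the reflection of the first, and the third is Lemma~\ref{der}(c).

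These relations let us slide a dot along a strand in any word in the generators of $B_n$. So we may send a dotted diagram $b$ to $\mu_ib$ or $b\mu_i$, where $i$ is either endpoint of the dotted strand. To see that this is a bimodule map, it remains to show that $b_1\mu_ib_2=0$ when $b_1,b_2$ are diagrams and the dot lies on a closed loop. Let $b_1$ join $i$ to $j$ by a cap, and let $b_2$ join $j$ to $l$ by a cup. Then $b_1 = \frac16b_1E_{ij}$ and $b_2 = \frac16E_{jl}b_2$. If $l=i$, we use the third relation. Otherwise $b_1\mu_ib_2 = b_1\mu_lb_2 = \frac16b_1\mu_l(E_{ij}b_2)$, where the dot lies on a shorter loop, and we induct.

We turn to surjectivity. By Proposition~\ref{valley}, the bimodule $\cQ(n,n)$ is generated by the classes of the words $rE_{p_1} \dotsm E_{p_\ell}$ with $r$ a merge. We induct on $\ell$. If two pairs meet, we proceed as in the proof of that proposition. An error term from Lemma~\ref{brauer} either factors through $n-1$ strands, or is an element of $\cS_n$ times a word of the same kind with smaller $\ell$. So let the pairs be disjoint. A pair not containing the strand $v$ is absorbed by the right action, and a pair missing the support of $r$ is absorbed by the left action. Thus $\ell \le 1$.

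If $\ell=0$, we get zero or a permutation of some $\mu_i$. If $\ell=1$, then apart from identity strands we get zero or a combination of forests with endpoints $x_1,x_2,v,y_1,y_2$. If $v$ shares a vertex with another endpoint, the forest has the form $g\mu_i$ or $\mu_ig$. If $v$ is the middle leg of a tree with three vertices, \eqref{CH} reduces us to the other cases. If $v$ is joined directly to another endpoint, then either $x_1,x_2$ or $y_1,y_2$ share a vertex, and the class is zero.

(c) Let $\cJ \subseteq B_n$ be the ideal generated by the $e_i$, and let $\Sigma_n \in B_n$ be the sum of all permutations. Lemma~\ref{null} says that
\begin{equation} \label{nullB}
\Sigma_4 \in \cJ\cS_4 \ \text{ in } \cS_4, \qquad (\mu_1+\mu_2+\mu_3)\Sigma_3 \in \cJ\cQ(3,3)+\cQ(3,3)\cJ.
\end{equation}
Let $\Pf \in B_4$ be the sum of all diagrams. It is fixed by permutations. Capping two of its endpoints gives $(-6+6)$ times the sum of all matchings of the other six, so $\Pf \cJ = 0$. By \eqref{nullB}, the image of $24\Pf = \Pf \Sigma_4$ in $\cS_4$ is zero. Any Pfaffian element of $B_n$ has at least four of its eight endpoints on one side. It therefore has the form $b\,(\Pf \otimes 1_{n-4})\,b'$ with $b,b' \in B_n$, and its image is zero.

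Now take a Pfaffian element of $B_n^\bullet$. Suppose one of the two extra endpoints is not among the eight. Then the element is zero, or it is a Pfaffian element of $B_n$ with a dot next to a fixed endpoint. In both cases its image is zero. If both extra endpoints are among the eight, the element has the form $2b\,(\Pf^\bullet \otimes 1_{n-3})\,b'$, where $\Pf^\bullet \in B_3^\bullet$ is the sum of all dotted diagrams. As before, $\Pf^\bullet$ is fixed by permutations and killed by $\cJ$, on both sides. Put
\[
z = \tfrac16\Sigma_3+\tfrac1{48}\Sigma_3e_1\Sigma_3 \in B_3.
\]
Since $e_1\Sigma_3e_1 = -8e_1$, we have $z\cJ = \cJ z = 0$. Also $z\Pf^\bullet z = \Pf^\bullet$. The dotted diagrams with a cup lie in $\cJ B_3^\bullet+B_3^\bullet\cJ$, and the others sum to an element with image $(\mu_1+\mu_2+\mu_3)\Sigma_3$. By \eqref{nullB}, the image of $\Pf^\bullet$ lies in $\cJ\cQ(3,3)+\cQ(3,3)\cJ$. Multiplying by $z$ on both sides shows that it is zero.
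\end{proof}

Let $N \ge 1$, and let $\bn = (n_0,\dotsc,n_N)$ be a sequence of nonnegative integers with $n_0=n_N=0$. A \emph{ladder of shape $\bn$} is a composite
\[
f_N \circ (f_{N-1} \otimes 1_\go) \circ \dotsb \circ (f_1 \otimes 1_\go^{\otimes (N-1)}) \in \cF(N,0), \qquad f_i \in \cF(n_{i-1}+1,n_i).
\]
We say that it \emph{lifts} the pure tensor $f_N \otimes \dotsb \otimes f_1$ in
\[
\cQ_\bn = \cQ(n_{N-1},n_N) \otimes_{\cS_{n_{N-1}}} \dotsb \otimes_{\cS_{n_1}} \cQ(n_0,n_1).
\]
By \eqref{easy}, $\cQ_\bn=0$ unless $\bn$ is a \emph{Motzkin path}, meaning that $|n_i-n_{i-1}| \le 1$ for all $i$. We order shapes componentwise.

\begin{lem} \label{span}
For each Motzkin path $\bn$, choose pure tensors spanning $\cQ_\bn$ and lift them to ladders. These ladders span $\cF(N,0)$. In particular, $\cF(N,0)$ is a finitely generated $\kk$-module.
\end{lem}

\begin{proof}
Every element of $\cF(N,0)$ is a ladder of shape $(0,1,\dotsc,N-1,0)$. If $f_i$ has one of the two forms killed in $\cQ(n_{i-1},n_i)$, then moving $g$ into the neighbouring factor gives a ladder of smaller shape. So, modulo ladders of smaller shape, the span of the ladders of shape $\bn$ is a quotient of $\cQ_\bn$. Now induct on the shape. Each $\cQ_\bn$ is finitely generated, by \eqref{easy} and Proposition~\ref{top}.
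\end{proof}

\section{The Albert algebra and a symplectic subgroup} \label{sec:albert}

Let $A$ be the split Albert algebra over $\kk$, with Jordan product $\circ$ and trace $\tr$. Its automorphism group scheme $G$ is split simple of type $F_4$ \cite{GPR24}. Modules are always modules over the group scheme. On $V = \ker(\tr)$ put
\[
(a,b) = \tfrac16\tr(a \circ b), \qquad ab = a \circ b-\tfrac13\tr(a \circ b)1_A.
\]
The form is perfect. The relations of Definition~\ref{Fdef} hold in $V$ over $\C$ by \cite[Ths.~5.1, 5.3]{GSZ21}. They therefore hold over $\Z[1/6]$, and so over $\kk$. We obtain a symmetric monoidal functor $\Phi$ from $\cF$ to $G$-modules with $\Phi(\go)=V$.

For the rest of this section, $\kk$ is a field. Number the fundamental weights $\omega_i$ as in \cite{GSZ21}, so that the highest root is $\theta=\omega_1$. The weights of $V$ are the short roots and zero, the latter with multiplicity two. Since the characteristic is not $3$, $V$ is the simple Weyl module of highest weight $\omega_4$. In particular, it is tilting.

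The coroot $\theta^\vee$ defines a grading $V = V_1 \oplus V_0 \oplus V_{-1}$ with pieces of dimensions $6,14,6$. The derived group of its centralizer is $L \cong \Sp_6$, and $W = V_1$ is the natural $L$-module. We have $V_{-1} \cong W$ and $V_0 \cong \Lambda^2_0W$. Here $\Lambda^2_0W$ is the complement of the invariant line in $\Lambda^2W$, which is simple. All three pieces are tilting $L$-modules.

The highest degree in $V^{\otimes n}$ is $n$, and the piece of this degree is $W^{\otimes n}$. Applying $\Phi$ and restricting therefore gives maps
\[
\tau \colon \cS_n \to \End_L(W^{\otimes n}), \qquad \tau \colon \cQ(n,n') \to \Hom_L(W^{\otimes n} \otimes V_{n'-n},W^{\otimes n'}),
\]
compatible with the algebra and bimodule structures.

Let $\Psi$ be the functor from $\cB$ to $L$-modules that sends the generating object to $W$, the cap to the symplectic form, and the crossing to minus the flip \cite{LZ15}. The multilinear case of the two fundamental theorems for the symplectic group \cite[\S6]{DP76} says that, over any field,
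\begin{equation} \label{FT}
\text{$\Psi$ is full, and its kernel is spanned by the Pfaffian elements.}
\end{equation}

\begin{prop} \label{tau}
All the maps $\tau$ are isomorphisms.
\end{prop}

\begin{proof}
For $a,b \in W$, the operator $D_{a,b}$ extends to a derivation of $A$ of degree $2$. It thus lies in the root space of $\theta$, and so $\tau(E)$ has rank at most one. If $\tau(E)$ were zero, then \eqref{nullB} would give $\Lambda^4W=0$, which is false. Since $E^2=6E$, the map $\tau(E)$ is six times the projection onto the invariant line of $W^{\otimes 2}$. That is, $\tau(E) = -\Psi(e_1)$. So the composite $B_n \to \cS_n \to \End_L(W^{\otimes n})$ is $\Psi$. By \eqref{FT} and Proposition~\ref{top}, $\tau$ is bijective on $\cS_n$, and hence on $\cQ(n-1,n)$.

A representative of the reflection in $\theta$ centralizes $L$ and exchanges $V_1$ with $V_{-1}$. So the bijectivity of $\tau$ is preserved by the identification $\cQ(n,n') \cong \cQ(n',n)$. This settles $\cQ(n,n-1)$.

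By \eqref{EH}, $\tau(H)$ is the identity on symmetric tensors. Hence the product $V_1 \times V_{-1} \to V_0$ is nonzero, and therefore so is the product $V_1 \times V_0 \to V_1$. The image of $\Psi(\varpi)$ is $\Lambda^2_0W$, and $\Hom_L(W \otimes \Lambda^2_0W,W)$ is one-dimensional by \eqref{FT}. We can thus identify $V_0$ with $\Lambda^2_0W$ in such a way that $\tau(\mu_1)$ is the image under $\Psi$ of a dotted strand. The composite of $B_n^\bullet \to \cQ(n,n)$ with $\tau$ is then $\Psi$, and we conclude again by \eqref{FT} and Proposition~\ref{top}.
\end{proof}

We use the following standard facts about split reductive groups \cite[II.4, II.A, II.E]{Jan03}.
\begin{itemize}
\item Modules with a Weyl filtration are closed under tensor product, as are tilting modules.
\item If $Y$ has a Weyl filtration and $Z$ is tilting, then $\Ext^1(Y,Z)=0$, and $\dim\Hom(Y,Z)$ depends only on the two characters.
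\item Let $\Lambda$ be a saturated set of dominant weights, and let $Y^\Lambda$ be the largest quotient of such a $Y$ whose dominant weights lie in $\Lambda$. Then $Y^\Lambda$ has a Weyl filtration, whose factors are those of $Y$ with highest weight in $\Lambda$. It embeds in a tilting module with dominant weights in $\Lambda$, and the cokernel has a Weyl filtration.
\end{itemize}

For a Motzkin path $\bn$, put $V_\bn = V_{n_1-n_0} \otimes \dotsb \otimes V_{n_N-n_{N-1}} \subseteq V^{\otimes N}$.

\begin{lem} \label{tilt}
Composing the maps $\tau$ gives an injection $\cQ_\bn \to \Hom_L(V_\bn,\kk)$. The dimension of $\cQ_\bn$ does not depend on the field $\kk$.
\end{lem}

\begin{proof}
Put $T_n = W^{\otimes n}$. Its dominant weights form the saturated set $\Lambda_n$ of partitions with at most three rows and of size $n, n-2, \dotsc$. Since $6$ is invertible, $\Lambda^jW$ is a summand of $T_j$ for $j \le 3$, and $\kk$ is a summand of $T_2$. Hence every indecomposable tilting module with highest weight in $\Lambda_n$ is a summand of $T_n$.

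Let $Y$ have a Weyl filtration and dominant weights in $\Lambda_n$, and let $Z$ be tilting. We claim that composition
\begin{equation} \label{comp}
\Hom_L(T_n,Z) \otimes_{\End_L(T_n)} \Hom_L(Y,T_n) \longrightarrow \Hom_L(Y,Z)
\end{equation}
is bijective. This is clear when $Y$ is a summand of a sum of copies of $T_n$. In general, the third fact above gives an exact sequence $0 \to Y \to T \to T'$ with $T,T'$ of that kind and with Weyl filtrations on the cokernels. By the vanishing of $\Ext^1$, both sides of \eqref{comp} turn it into a right exact sequence. The claim follows.

Define $Y_0=\kk$ and $Y_i = (Y_{i-1} \otimes V_{n_i-n_{i-1}})^{\Lambda_{n_i}}$. Apply Proposition~\ref{tau}, and \eqref{comp} with $Y=Y_{i-1}$ and $Z = T_{n_i} \otimes V_{n_i-n_{i-1}}^*$. By induction on $i$, composition gives
\[
\cQ(n_{i-1},n_i) \otimes_{\cS_{n_{i-1}}} \dotsb \otimes_{\cS_{n_1}} \cQ(n_0,n_1) \cong \Hom_L(Y_{i-1} \otimes V_{n_i-n_{i-1}},T_{n_i}) = \Hom_L(Y_i,T_{n_i}).
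\]
Thus $\cQ_\bn \cong \Hom_L(Y_N,\kk)$. The module $Y_N$ is a quotient of $V_\bn$, and its character does not depend on $\kk$.
\end{proof}

\section{The functor}

\begin{theo} \label{main}
Let $\kk$ be a commutative ring in which $6$ is invertible.
\begin{enumerate}
\item The functor $\Phi$ is fully faithful. Each $\cF(m,n)$ is a free $\kk$-module, whose rank does not depend on $\kk$.
\item If $\kk$ is a field, then $\Phi$ induces an equivalence of symmetric monoidal categories $\Kar(\cF) \simeq \Tilt(G)$. Ladders lifting bases of pure tensors of the spaces $\cQ_\bn$ form a basis of $\cF(N,0)$.
\end{enumerate}
\end{theo}

\begin{proof}
By duality, it suffices to treat the spaces $\cF(N,0)$. The case $N=0$ is Proposition~\ref{valley}, so let $N \ge 1$.

First let $\kk$ be a field. For each Motzkin path $\bn$, choose a basis of $\cQ_\bn$ consisting of pure tensors, and lift it to ladders. These span $\cF(N,0)$ by Lemma~\ref{span}. Consider the image under $\Phi$ of a ladder of shape $\bn'$, restricted to $V_\bn$. Its first $i$ factors land in the degree $n_i$ piece of $V^{\otimes n_i'}$. So the restriction vanishes unless $\bn' \ge \bn$, and for $\bn'=\bn$ it is the composite of the maps $\tau(f_i)$. Suppose that $\Phi$ kills a nontrivial combination of our ladders. Choose a maximal shape $\bn$ that occurs, and restrict to $V_\bn$. Only ladders of shape $\bn$ contribute, contradicting Lemma~\ref{tilt}. Hence the ladders form a basis and $\Phi$ is faithful.

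By Lemma~\ref{tilt}, $d_N = \dim\cF(N,0)$ does not depend on the field. Neither does $\dim\Hom_G(V^{\otimes N},\kk)$, since $V^{\otimes N}$ is tilting. The two numbers agree over $\C$, where $\Phi$ is full by \cite[Prop.~5.2]{GSZ21}. So $\Phi$ is full over every field.

Each fundamental weight is the highest weight of a summand of a tensor power of $V$. For $\omega_4,\omega_3,\omega_2$ take $V$, $\Lambda^2V$, $\Lambda^3V$. For $\omega_1$ take the image of $\Phi(E)$, which embeds in the adjoint module and contains the root space of $\theta$ by the proof of Proposition~\ref{tau}. Taking tensor products, we see that every indecomposable tilting module is a summand of a tensor power of $V$. This proves (b).

Now put $R=\Z[1/6]$ and $X=\Hom_R(V_R^{\otimes N},R)$. Since $\cF$ is given by a presentation, $\cF_\kk = \cF_R \otimes_R \kk$. The module $\cF_R(N,0)$ is finitely generated by Lemma~\ref{span}, and all its fibres have dimension $d_N$, so it is free. The map $\Phi \colon \cF_R(N,0) \to X$ is injective on every fibre. It is thus a split injection, with free cokernel $X'$.

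The invariants in $X \otimes \kk$ form the kernel of $\partial \otimes \kk$, where $\partial \colon X \to X \otimes R[G]$ is the coaction minus the trivial coaction. By the case of fields, the induced map $X' \to X \otimes R[G]$ is injective on every fibre. Its target is torsion-free, so its cokernel is torsion-free, hence flat. It therefore stays injective after tensoring with any $\kk$. Thus $\Phi$ maps $\cF_\kk(N,0)$ isomorphically onto the invariants, proving (a).
\end{proof}

\section{Small primes and component-planar graphs}

We first show that the hypothesis on $\kk$ cannot be weakened. The relations of Definition~\ref{Fdef} have $2$ in their denominators, but this depends on the normalization. Take $\tr(a \circ b)$ as the cap, and twice our product as the merge. Both are defined on the traceless part of the split Albert algebra over $\Z[1/3]$. The resulting category is $\cF_{28/3,26}$, in the notation of \cite{GSZ21}. The bigon is now $\frac{28}3$, and the right side of \eqref{CH} acquires a factor $\frac23$. The square has coefficients $\frac{20}9$ on the two noncrossing matchings, $\frac{10}3$ on the two trees, and $-4$ on the crossing. The pentagon has coefficients $-\frac43,-\frac79,1$. So the category and the functor make sense in characteristic $2$.

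\begin{prop} \label{two}
Over a field of characteristic $2$, the functor $\Phi$ on $\cF_{28/3,26}$ is not faithful.
\end{prop}

\begin{proof}
In characteristic $2$, all the relations are satisfied in the Brauer category with loop value $0$, if we send the vertex to zero. Hence the permutations of $27$ strands are linearly independent in $\cF_{28/3,26}$. Their alternating sum acts by zero on $V^{\otimes 27}$.
\end{proof}

\begin{rem} \label{three}
In characteristic $3$, the unit $1_A$ lies in $V$, the trace form on $V$ is degenerate, and $\Phi$ is not defined. Replacing $V$ by $A$ cannot restore Theorem~\ref{main}(b). Indeed, $A$ is then the indecomposable tilting module of highest weight $\omega_4$, and its dimension is $27$. By the argument of \cite{BC86}, every summand of a positive tensor power of $A$ has dimension divisible by $3$. But the adjoint module is a simple tilting module of dimension $52$.
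\end{rem}

We now return to a nonzero ring $\kk$ in which $6$ is invertible. A graph is \emph{component-planar} if each of its connected components can be drawn without crossings, with its endpoints in their given positions. This is the notion behind the lists of $5$ and $15$ graphs in \cite[\S5]{GSZ21}. Conjecture~5.9 of that paper asserts that the component-planar graphs with no cycle of length less than six span $\cF(m,n)$. We disprove it by computing the trace of rotation, as in the theory of cyclic sieving \cite{Wes16}.

\begin{theo} \label{false}
If $m+n=6$, then the component-planar graphs with no cycle of length less than six do not span $\cF(m,n)$.
\end{theo}

\begin{proof}
We may take $m=6$ and $n=0$, and discard closed loops, which are scalars. By \cite{Kup96}, the numbers of planar trivalent graphs in a disc with $0,1,\dotsc,6$ endpoints and no inner face with fewer than six sides are $1,0,1,1,4,10,35$. Planar forests and the hexagon account for all of them. So the connected ones with $2,3,4,6$ endpoints number $1,1,2,15$. Sorting by the partitions $2+2+2$, $3+3$, $4+2$ and $6$ of the endpoints, the graphs in the statement number
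\[
15+10+15 \cdot 2+15 = 70.
\]
Over $\C$, the multiplicities of the simple summands of $V^{\otimes 3}$ are $1,2,1,4,5,3,2,3,1$ \cite[\S4]{GSZ21}. By Theorem~\ref{main}, $\cF(6,0)$ is free of rank equal to the sum of their squares, which is also $70$. So if the graphs span, they form a basis.

Rotation of the six endpoints permutes the graphs. It fixes exactly three of them: the three diameters, the two interlaced tripods, and the hexagon. If the graphs were a basis, the trace of rotation would be $3$.

By Theorem~\ref{main}, this trace can be computed over $\C$. There it is the average of $\chi_V(g^6)$ over the compact group, where $\chi_V$ is the character of $V$. By Weyl's integration formula, this average is
\[
\sum_w \sgn(w)\, m\big(\tfrac16(\rho-w\rho)\big).
\]
Here $w$ runs over the Weyl group, $\rho$ is half the sum of the positive roots, and $m(\cdot)$ is the weight multiplicity in $V$. The identity contributes $2$. Any other nonzero term has $\rho-w\rho=6\beta$ for a short root $\beta$. Comparing lengths gives $\langle \rho,\beta^\vee \rangle=6$, and then $w$ is the reflection in $\beta$. In standard coordinates, $\rho=\frac12(11,5,3,1)$, and the short roots are the $\pm\varepsilon_i$ and $\frac12(\pm1,\pm1,\pm1,\pm1)$. The only solution is $\beta=\frac12(1,1,-1,-1)$. So the trace is $2-1=1$. Since $3 \ne 1$ in $\kk$, the graphs do not span.
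\end{proof}

\end{document}
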